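\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\Norm}[2]{\|#1\|_{#2}}

\numberwithin{equation}{section}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

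\title{Schatten class estimates for commutators with arbitrary weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the singular values of elliptic singular integrals and their iterated commutators
$$
[b_M,\dots,[b_1,T]\dots]:L^2(\sigma)\to L^2(\omega),
$$
where the measures $\sigma,\omega$ on $\R^d$ and the complex symbols $b_j$ are arbitrary. For smooth kernels, membership in the Schatten--Lorentz class $S^{p,q}$ is characterized for all $1<p<\infty$ by counting the disjoint regions that have a large local $A_2$ constant. The same criterion applies to products of Hankel operators, to finite sums of products of Toeplitz operators, and to embeddings of arbitrary model spaces.
\end{abstract}

\maketitle

\section{Introduction and preliminaries}

The Schatten class theory of commutators starts with the Hilbert transform $H$. Working with Hankel operators, Peller \cite{Pel} proved that
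$$
\Norm{[b,H]}{S^p}\sim\Norm{b}{\dot B^{1/p}_{p,p}(\R)},\qquad 1<p<\infty.
$$
Janson and Wolff \cite{JW} found the analogue on $\R^d$, $d\geq2$, for $p>d$, and Rochberg and Semmes \cite{RS} treated the Lorentz scale $S^{p,q}$. Hyt\"onen \cite{HyMet,HyRough} has carried the theory to non-degenerate kernels on doubling metric measure spaces. Commutators between two different weighted spaces were taken up by Lacey, Li and Wick \cite{LLW}, who characterized the Hilbert--Schmidt class for $H$ and raised the problem for other exponents. The Riesz transforms are treated in \cite{LLWW}. In all these results there is a single symbol, the measures are doubling, and the weights belong to $A_2$.

Several classical operators lie outside this framework. Compactness of a product of two Hankel operators was characterized by Axler, Chang and Sarason \cite{ACS} and Volberg \cite{Vol}, and sums of products of Toeplitz operators were treated by Guo and Zheng \cite{GZ}. For the Schatten classes we know only of partial results, see \cite{VI}, and see \cite{LR} for truncated Toeplitz operators. The real-variable counterpart of a Hankel product is the commutator $[b_2,[b_1,T]]$ with two different symbols, studied in \cite{HLO}. The embedding of a model space into $L^2(\mu)$ is a commutator between two unrelated measures. Baranov \cite{Bar} characterized its Schatten classes for one-component inner functions, and gave separate necessary and sufficient conditions in general.

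Behind these questions is the two-weight problem. For the operator norm it is solved for $H$ in \cite{LSSU,Lac}, but no condition of $A_2$ type is sufficient by itself, see \cite{Naz,KT}. We show that for Schatten norms the local $A_2$ constants do suffice, in every dimension and for commutators of every order.

Let $\sigma,\omega$ be Radon measures on $\R^d$. We consider kernels
\begin{equation}\label{eq:k}
k(x,y)=\Phi(x,y)K(x,y),\qquad \Phi(x,y)=\sum_{i=1}^ru_i(x)v_i(y),
\end{equation}
where $u_i\in L^2_{\rm loc}(\omega)$, $v_i\in L^2_{\rm loc}(\sigma)$, and $K$ is an elliptic kernel as in Definition \ref{defn:K}. Write $\Norm{k}{E\times F}$ for the norm of $k$ in $L^2(E\times F,\omega\times\sigma)$. The \emph{local $A_2$ constant} of a bounded Borel set $U$ is
$$
A(U)=\sup_{P\text{ cube}}\max\Big\{\Norm{k}{(U\cap P)\times(U\setminus3P)},\ \Norm{k}{(U\setminus3P)\times(U\cap P)}\Big\}.
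$$
A \emph{shell} is a cube from which at most one cube has been removed. We define the non-increasing sequence $a=(a_n)_{n\geq1}$ by
\begin{equation}\label{eq:a}
a_n=\sup\Big\{\min_{1\leq j\leq n}A(U_j):U_1,\dots,U_n\text{ are pairwise disjoint shells}\Big\}.
\end{equation}
Thus $a_n>t$ means that there are $n$ disjoint shells with $A>t$. Only the size $|k|$ of the kernel enters this definition.

\begin{thm}\label{thm:main}
Let $k$ be as in \eqref{eq:k}. Set $\rho=1$ if $K$ is smooth and $\rho=2$ otherwise.
\begin{enumerate}[(i)]
\item Every bounded operator $T$ with kernel $k$ satisfies
\begin{equation}\label{eq:lower}
a_n\lesssim\frac1n\sum_{j\leq n}s_j(T),\qquad n\geq1.
\end{equation}
\item If $\sum_ja_j/j<\infty$, then there is a compact operator $T$ with kernel $k$ such that
\begin{equation}\label{eq:upper}
\frac1n\sum_{j\leq n}s_j(T)\lesssim\Big(\frac1n\sum_{j\leq n}a_j^\rho\Big)^{1/\rho}+\sum_{j>n}\frac{a_j}j,\qquad n\geq1.
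\end{equation}
If $\sigma$ and $\omega$ have no common atoms, no other compact operator has kernel $k$.
\end{enumerate}
In particular, for $\rho<p<\infty$ and $0<q\leq\infty$, the function $k$ is the kernel of an operator in $S^{p,q}$ if and only if $a\in\ell^{p,q}$. For the operator in (ii) the bounds are as follows.
\begin{center}
\renewcommand{\arraystretch}{1.5}
\begin{tabular}{c|c|c}
 & $K$ elliptic & $K$ elliptic and smooth\\ \hline
$p=1$ & $\Norm{a}{\ell^{1,\infty}}\lesssim\Norm{T}{S^1}$ & $\Norm{a}{\ell^{1,\infty}}\lesssim\Norm{T}{S^1}\lesssim\Norm{a}{\ell^1}$\\ \hline
$1<p\leq2$ & $\Norm{a}{\ell^{p,q}}\lesssim\Norm{T}{S^{p,q}}$ & $\Norm{T}{S^{p,q}}\sim\Norm{a}{\ell^{p,q}}$\\ \hline
$2<p<\infty$ & $\Norm{T}{S^{p,q}}\sim\Norm{a}{\ell^{p,q}}$ & $\Norm{T}{S^{p,q}}\sim\Norm{a}{\ell^{p,q}}$\\ \hline
$p=\infty$ & $a_1\lesssim\|T\|\lesssim\sum_ja_j/j$ & $a_1\lesssim\|T\|\lesssim\sum_ja_j/j$
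\end{tabular}
\end{center}
\end{thm}

The next theorem answers the questions recalled above for $1<p<\infty$. Here $H^2$ is the Hardy space of the disc $\D$, $m_\T$ is normalized arc length, and $e_w(z)=(1-z\bar w)^{-1}$.

\begin{thm}\label{thm:app}
Let $1<p<\infty$ and $0<q\leq\infty$. Each of the following operators belongs to $S^{p,q}$ if and only if $a\in\ell^{p,q}$, and the two norms are comparable.
\begin{enumerate}[(a)]
\item The commutator of order $M\geq0$ with kernel
$$
k(x,y)=K(x,y)\prod_{j=1}^M\big(b_j(x)-b_j(y)\big).
$$
Here $K$ is elliptic and smooth, $\sigma,\omega$ have no common atoms, and the products of all subfamilies of $b_1,\dots,b_M$ are in $L^2_{\rm loc}(\sigma+\omega)$.
\item A bounded operator $X$ on $H^2$ such that
$$
\Phi_X(z,w):=(1-z\bar w)\langle Xe_w,e_z\rangle=\sum_{i=1}^ru_i(z)\overline{v_i(w)},\qquad u_i,v_i\in H^2.
$$
Here $\sigma=\omega=m_\T$ and $|k|=|\Phi_X(z,w)|/|z-w|$. This covers every finite sum of finite products of Toeplitz operators with bounded symbols. It also covers $X=H_{\bar f}^*H_{\bar g}$ with $f,g\in\mathrm{BMOA}$, for which
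$$
\Phi_X(z,w)=P_+(f\bar g)(z)+P_-(f\bar g)(w)-f(z)\overline{g(w)}.
$$
\item The embedding $H^2\ominus\theta H^2\to L^2(\mu)$, where $\theta$ is any inner function and $\mu$ is a finite measure on $\D$. Here $\sigma=m_\T$, $\omega=\mu$ and $k=(\theta(z)-\theta(w))/(z-w)$.
\end{enumerate}
\end{thm}

To our knowledge, part (a) is new already for the two-weight Hilbert transform, that is, for $d=1$ and $M=0$. The equivalence fails at both endpoints $p=1$ and $p=\infty$, and for general measures the sequence $a$ cannot be replaced by a Besov-type sum over cubes, see Remark \ref{rem:sharp}. We do not characterize the trace class or boundedness. Kernels with zeros, such as that of a single Riesz transform when $d\geq2$, are not covered.

The lower bound comes from the approximate weak factorization argument, introduced by Hyt\"onen \cite{HyLpLq} and developed for rectangles by Oikari \cite{Oik}. There one tests only on separated sets, freezes the kernel, and absorbs the error into a quantity known in advance to be finite. In \cite{Oik} the function that is factorized is dual to $b$, and the argument divides by $T1_{\widetilde R}$ for a reflected rectangle $\widetilde R$. With arbitrary measures such a rectangle may carry no mass. We factorize the kernel itself instead, and the finite rank of $\Phi$ takes the place of the division.

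The upper bound is a stopping time argument. Estimating singular values through adapted partitions goes back to Birman and Solomyak \cite{BS}. Counting functions like \eqref{eq:a} were used for Hardy operators by Edmunds, Evans and Harris \cite{EEH}, and on trees in \cite{EHL}. The splitting into off-diagonal blocks of nearly finite rank is the idea behind hierarchical matrices \cite{Hac}. The new point is that the partitions can be chosen so that the norm of the remainder is controlled without any two-weight theorem.

\subsection{Singular integrals}

\begin{defn}\label{defn:K}
A continuous function $K:\{(x,y)\in\R^d\times\R^d:x\neq y\}\to\C^m$ is an \emph{elliptic kernel} if, for some $\lambda>0$,
$$
|K(x,y)|\sim|x-y|^{-\lambda},
$$
and, whenever $|x-x'|\leq|x-y|/2$,
$$
|K(x,y)-K(x',y)|+|K(y,x)-K(y,x')|\leq\varpi\Big(\frac{|x-x'|}{|x-y|}\Big)|x-y|^{-\lambda},
$$
where $\varpi$ is non-decreasing and $\varpi(t)\to0$ as $t\to0$. It is \emph{smooth} if it is also of class $C^{d+1}$ and
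\begin{equation}\label{eq:smooth}
|\partial_x^\alpha K(x,y)|+|\partial_y^\alpha K(x,y)|\lesssim|x-y|^{-\lambda-|\alpha|},\qquad|\alpha|\leq d+1.
\end{equation}
\end{defn}

The Hilbert, Cauchy and Beurling kernels, the vector Riesz kernels $(x-y)/|x-y|^{\lambda+1}$ and the kernels of fractional integrals are all elliptic and smooth.

\begin{defn}
A bounded operator $T:L^2(\sigma)\to L^2(\omega;\C^m)$ \emph{has kernel $k$} if, for all disjoint compact sets $E$ and $F$,
$$
1_ET(1_Ff)(x)=1_E(x)\int_Fk(x,y)f(y)\ud\sigma(y),\qquad f\in L^2(\sigma).
$$
\end{defn}

By taking closures, the same formula holds for bounded Borel sets at a positive distance. As with the off-support norms of \cite{Oik}, we treat commutators through their kernels.

\subsection{Basic notation}
Cubes are half-open with sides parallel to the axes, and $\ell(P)$ and $c_P$ denote the side length and the centre. We write $s_j(T)$ for the distance from $T$ to the operators of rank less than $j$, and $\Norm{T}{S^{p,q}}=\Norm{(s_j(T))}{\ell^{p,q}}$, $S^p=S^{p,p}$. We use Ky Fan's formula \cite{GK},
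\begin{equation}\label{eq:KyFan}
\sum_{j\leq n}s_j(T)=\sup\sum_j|\langle Tf_j,g_j\rangle|,
\end{equation}
where the supremum is over orthonormal systems $(f_j)$, $(g_j)$ of length at most $n$. It shows that the left-hand side is a norm, and that this norm is lower semicontinuous in the weak operator topology.

Implicit constants may depend on $d,m,r,p,q$ and on the data in Definition \ref{defn:K}. They never depend on $\sigma,\omega,u_i,v_i$ or $n$.

\section{Approximate weak factorization with arbitrary weights}

We call bounded Borel sets $E,F$ a \emph{separated pair} if, for some cube $P$, one of them lies in $P$ and the other in $\R^d\setminus3P$. Then $\Norm{k}{E\times F}<\infty$, by the local integrability of $u_i$ and $v_i$.

\begin{prop}\label{prop:awf}
Let $E,F$ be a separated pair. Then $E\times F$ is the disjoint union of a bounded number of product sets $R=E'\times F'$, on each of which
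\begin{equation}\label{eq:awf}
k(x,y)=\sum_{i=1}^{rm}g_i(x)\overline{f_i(y)}+\widetilde k(x,y).
\end{equation}
Here $f_i\in L^2(F',\sigma)$, $g_i\in L^2(E',\omega;\C^m)$, and
$$
\sum_i\|f_i\|\|g_i\|\leq2\sqrt{rm}\,\Norm{k}{R},\qquad\Norm{\widetilde k}{R}\leq\tfrac12\Norm{k}{R}.
$$
\end{prop}

\begin{proof}
Suppose first that $E\subset P$ and $F\cap3P=\emptyset$. Divide $P$ into $N^d$ congruent cubes $P'$, where $N\geq2\sqrt d$, and let $R=(E\cap P')\times F$. On $R$ we have $|x-y|\geq\ell(P)$ and $|x-c_{P'}|\leq\sqrt d\,\ell(P)/N$. Hence
$$
|K(x,y)-K(c_{P'},y)|\leq C\varpi(\sqrt d/N)|K(x,y)|\leq\tfrac12|K(x,y)|,
$$
once $N$ is fixed large enough.

Put $k_0(x,y)=\Phi(x,y)K(c_{P'},y)$ and $\widetilde k=k-k_0$. Then $|\widetilde k|\leq|k|/2$ and $|k_0|\leq2|k|$ on $R$. The integral operator with kernel $1_Rk_0$ has rank at most $rm$, because each component of its output is a linear combination of the $u_i$. Its singular value decomposition gives the functions $f_i,g_i$. The sum $\sum_i\|f_i\|\|g_i\|$ is its trace norm, which is at most $\sqrt{rm}\,\Norm{k_0}{R}$.

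If instead $F\subset P$ and $E\cap3P=\emptyset$, we split $F$ and use $k_0(x,y)=\Phi(x,y)K(x,c_{P'})$, which gives an operator of rank at most $r$.
\end{proof}

\begin{prop}\label{prop:test}
Let $T$ be a bounded operator with kernel $k$. For every separated pair,
$$
\Norm{k}{E\times F}\lesssim\|1_ET1_F\|.
$$
\end{prop}

\begin{proof}
Let $R$ be one of the sets in Proposition \ref{prop:awf}. Taking the inner product of $k$ with \eqref{eq:awf} in $L^2(R)$ gives
$$
\Norm{k}{R}^2=\sum_i\langle Tf_i,g_i\rangle+\langle k,\widetilde k\rangle_{L^2(R)}
\leq2\sqrt{rm}\,\|1_ET1_F\|\Norm{k}{R}+\tfrac12\Norm{k}{R}^2.
$$
The last term is finite and can be absorbed. It remains to sum over the sets $R$.
\end{proof}

For smooth kernels there is also an exact factorization, with infinitely many terms. It uses the familiar Fourier expansion of a kernel away from the diagonal.

\begin{lem}\label{lem:trace}
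Let $L$ be a $\C^m$-valued kernel with $|L(x,y)|\lesssim|x-y|^{-\lambda}$. If $\rho=1$, assume also that $L$ satisfies \eqref{eq:smooth}. For every separated pair, the operator with kernel $1_{E\times F}\Phi L$ has $S^\rho$ norm $\lesssim\Norm{k}{E\times F}$.
\end{lem}

\begin{proof}
For $\rho=2$ this follows from $|L|\lesssim|K|$. Let $\rho=1$, and let $E\subset P$ and $F\cap3P=\emptyset$, the other case being symmetric. Take a smooth cut-off $\phi$ at scale $\ell(P)$, equal to $1$ on $P$ and supported in the interior of $2P$. For $x\in2P$ and $y\notin3P$ we have $|x-y|\sim|c_P-y|\geq\ell(P)$. Expanding $\phi L(\cdot,y)$ in a Fourier series on $2P$ and integrating by parts $d+1$ times, we obtain
$$
L(x,y)=\sum_{\nu\in\Z^d}e^{\pi i\nu\cdot x/\ell(P)}\gamma_\nu(y),\qquad|\gamma_\nu(y)|\lesssim(1+|\nu|)^{-d-1}|K(x,y)|
$$
on $E\times F$. After multiplication by $\Phi$, the term with index $\nu$ is the kernel of an operator of rank at most $rm$. Its trace norm is therefore $\lesssim(1+|\nu|)^{-d-1}\Norm{k}{E\times F}$, and these bounds are summable.
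\end{proof}

\section{Lower bound and Schatten norms}

In this section we prove all of Theorem \ref{thm:main} except the existence of an operator satisfying \eqref{eq:upper}, which is the subject of Section \ref{sect:upper}.

\subsection{The lower bound}
Let $U_1,\dots,U_n$ be disjoint shells with $A(U_j)>0$. By Proposition \ref{prop:test} we have $A(U_j)\lesssim\|1_{U_j}T1_{U_j}\|$. Hence there are unit vectors $f_j,g_j$, vanishing outside $U_j$, such that $A(U_j)\lesssim|\langle Tf_j,g_j\rangle|$. Both systems are orthonormal, and \eqref{eq:KyFan} gives
$$
n\min_jA(U_j)\lesssim\sum_{j\leq n}s_j(T).
$$
This proves \eqref{eq:lower}.

\subsection{Uniqueness}\label{sect:unique}
For a bounded operator $Z$, let $\Pi_jZ=\sum_Q1_QZ1_Q$, where the sum is over the standard dyadic cubes of side length $2^{-j}$. Then $\|\Pi_jZ\|\leq\|Z\|$. If $Z$ has kernel zero, then $1_EZ1_F=0$ for all disjoint Borel sets by inner regularity, so that $Z=\Pi_jZ$.

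Suppose that $\sigma,\omega$ have no common atoms, so that the diagonal has $\omega\times\sigma$ measure zero. If $Z$ has finite rank, then $\Norm{\Pi_jZ}{S^2}\to0$ by dominated convergence. By approximation, $\|\Pi_jZ\|\to0$ for every compact $Z$. Thus a compact operator with kernel zero vanishes.

\subsection{The Schatten norms}
A non-increasing sequence $c$ satisfies $\Norm{c}{\ell^{p,q}}\sim\Norm{(2^{j/p}c_{2^j})_{j\geq0}}{\ell^q}$. Put $\alpha_j=2^{j/p}a_{2^j}$ and $\zeta_j=2^{j/p}s_{2^j}(T)$. With $n=2^J$, the estimates \eqref{eq:lower} and \eqref{eq:upper} give
$$
\alpha_J\lesssim\sum_{j\leq J}2^{-(J-j)(1-\frac1p)}\zeta_j,\qquad
\zeta_J\lesssim\sum_{j\leq J}2^{-(J-j)(\frac1\rho-\frac1p)}\alpha_j+\sum_{j\geq J}2^{-\frac{j-J}p}\alpha_j.
$$
Convolution with a geometrically decaying sequence is bounded on every $\ell^q$. This gives the lower bounds in the table for $1<p<\infty$ and the upper bounds for $\rho<p<\infty$. Note that $a\in\ell^{p,q}$ implies $\sum_ja_j/j<\infty$. The row $p=\infty$ is the case $n=1$, and the row $p=1$ follows on multiplying \eqref{eq:lower} and \eqref{eq:upper} by $n$.

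\begin{rem}\label{rem:sharp}
Let $d=1$ and $K(x,y)=1/(x-y)$.

For Lebesgue measure and $b(x)=(x+i)^{-1}$, the commutator has the rank one kernel $-(x+i)^{-1}(y+i)^{-1}$. Dividing $[0,1)$ into $n$ equal intervals shows that $a_n\gtrsim1/n$. So the equivalence fails for $p=1$.

For $\Phi=1$, the number $a_1$ is dominated by the Poisson $A_2$ constant of the pair. That constant does not control the two-weight norm of $H$ \cite{Naz,KT}, so the equivalence fails for $p=\infty$.

If $\omega$ is a point mass, the operator has rank one. All its Schatten norms then equal the $\ell^2$ norm of the contributions of the dyadic annuli around that point. So for $p\neq2$ the $\ell^p$ sum of such contributions is not the right quantity.
\end{rem}

\section{Upper bound}\label{sect:upper}

Throughout this section we assume that $\sum_ja_j/j<\infty$.

\subsection{Model operators}
Consider the dyadic grids
$$
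\calD^t=\big\{2^{-j}([0,1)^d+\nu+(-1)^jt):j\in\Z,\ \nu\in\Z^d\big\},\qquad t\in\{0,\tfrac13\}^d.
$$
By the one-third trick, every cube $P$ is contained in a cube of one of these grids with side length at most $6\ell(P)$.

For each cube $I$ of these grids, take a smooth cut-off $0\leq\phi_I\leq1$ at scale $\ell(I)$. We require that it is supported in the interior of $I$ and equals $1$ at the points whose distance from $I^c$ is at least $\ell(I)/24$. Take also a smooth function $0\leq\eta\leq1$ with $\eta=0$ on $[0,1/48]$ and $\eta=1$ on $[1/24,\infty)$. Set
$$
\theta_I(x,y)=\phi_I(x)\phi_I(y)\eta\Big(\frac{|x-y|}{\ell(I)}\Big),\qquad\Theta=\sum_t\sum_{I\in\calD^t}\theta_I.
$$
Then
\begin{equation}\label{eq:supp}
\theta_I(x,y)\neq0\quad\Longrightarrow\quad x,y\in I\ \text{ and }\ |x-y|\geq\ell(I)/48,
\end{equation}
so the sum has bounded overlap. Given $x\neq y$, apply the one-third trick to the cube with centre $x$ and side length $4|x-y|$. The resulting cube $I$ has $\theta_I(x,y)=1$. Hence $\Theta\geq1$ off the diagonal.

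Fix $t$ and a non-empty finite family $\calH\subset\calD^t$, and put
$$
L=\frac K\Theta\sum_{I\in\calH}\theta_I.
$$
By \eqref{eq:supp} and the Leibniz rule, $L$ satisfies the hypotheses of Lemma \ref{lem:trace}, uniformly in $\calH$. It has compact support away from the diagonal, so $\Phi L$ is the kernel of a Hilbert--Schmidt operator $G$. We call $G$ a \emph{model operator}, and we keep it fixed until Section \ref{sect:end}.

\subsection{Subtrees and cuts}
Choose $\ell_0\in2^{\Z}$ with $\sqrt d\,\ell_0<\ell(I)/48$ for all $I\in\calH$. Let $\calT$ be the finite family of those $Q\in\calD^t$ that lie in some cube of $\calH$ and have $\ell(Q)\geq\ell_0$. The cubes of $\calT$ with side length $\ell_0$ are called \emph{leaves}.

A \emph{subtree} is a family $\calU\subset\calT$ that has a largest cube, its \emph{top}, and contains every dyadic cube between any of its members and the top. Let $\calU^*$ be the union of the leaves that belong to $\calU$. For a subtree $\calU$, and for a partition $\calP$ of $\calT$ into subtrees, we write
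$$
G_{\calU}=1_{\calU^*}G1_{\calU^*},\qquad G_{\calP}=\sum_{\calU\in\calP}G_{\calU}.
$$
Let $\calP_0$ be the partition into maximal subtrees. By \eqref{eq:supp}, we have $G=G_{\calP_0}$, and $1_QG1_Q=0$ for every leaf $Q$.

To \emph{cut} $\calU$ at a cube $Q\in\calU$ other than the top is to split it into the two subtrees $\{Q'\in\calU:Q'\subset Q\}$ and $\{Q'\in\calU:Q'\not\subset Q\}$. A cut removes from $G_{\calU}$ the operator
$$
D(\calU,Q)=1_{\calU^*\cap Q}G1_{\calU^*\setminus Q}+1_{\calU^*\setminus Q}G1_{\calU^*\cap Q}.
$$
We define
$$
B(\calU)=\max_{Q\in\calU}\Norm{D(\calU,Q)}{S^\rho}.
$$
This function has three properties.
\begin{enumerate}[(B1)]
\item If $\calV\subset\calU$, then $B(\calV)\leq B(\calU)$, since $D(\calV,Q)=1_{\calV^*}D(\calU,Q)1_{\calV^*}$.
\item If $\calU$ consists of one cube, then $B(\calU)=0$.
\item If $B(\calU)=0$, then $G_{\calU}=0$, since $1_QG_{\calU}=1_QD(\calU,Q)$ for every leaf $Q\in\calU$.
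\end{enumerate}
Let $\beta_n$ be the maximum of $\min_{j\leq n}B(\calU_j)$ over all $n$ pairwise disjoint subtrees $\calU_1,\dots,\calU_n$. We put $\beta_n=0$ for $n>\#\calT$.

\begin{lem}\label{lem:beta}
We have $\beta_n\lesssim a_{\lceil n/2\rceil}$.
\end{lem}

\begin{proof}
We first show that
\begin{equation}\label{eq:BA}
B(\calU)\lesssim A(U)\qquad\text{for every shell }U\supset\calU^*.
\end{equation}
Let $Q\in\calU$. Suppose that $L(x,y)\neq0$ and exactly one of $x,y$ is in $Q$. Then the cube $I\in\calH$ in \eqref{eq:supp} strictly contains $Q$, and so $|x-y|\geq\ell(Q)/24$. Divide $Q$ into a bounded number of congruent cubes $P$ with $2\sqrt d\,\ell(P)<\ell(Q)/24$. It follows that
$$
D(\calU,Q)=\sum_P\big(1_{E_P}G1_{F_P}+1_{F_P}G1_{E_P}\big),
$$
where $E_P=\calU^*\cap P$ and $F_P=\calU^*\setminus(Q\cup3P)$. Lemma \ref{lem:trace} bounds the $S^\rho$ norm of each term by $CA(U)$, which proves \eqref{eq:BA}.

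Now let $\calU_1,\dots,\calU_n$ be disjoint subtrees with tops $Q_1,\dots,Q_n$. The sets
$$
U_j=Q_j\setminus\bigcup_{Q_i\subsetneq Q_j}Q_i
$$
are pairwise disjoint. Moreover $\calU_j^*\subset U_j$, since a leaf of $\calU_j$ inside $Q_i\subsetneq Q_j$ would force $Q_i\in\calU_j$. Under inclusion the tops form a forest with fewer than $n$ edges. Hence at least $\lceil n/2\rceil$ of them have at most one child in this forest, and for these $U_j$ is a shell. The claim follows from \eqref{eq:BA}.
\end{proof}

\subsection{The stopping time}
We call a non-negative function $\varphi$ on subtrees a \emph{control} if it vanishes on subtrees with one cube and
$$
\sum_j\varphi(\calU_j)\leq\varphi(\calU)\qquad\text{for pairwise disjoint subtrees }\calU_j\subset\calU.
$$
In particular, a control is monotone.

\begin{lem}\label{lem:stop}
Let $\varphi$ be a control and $\tau>0$. Every subtree $\calU$ can be split, by at most $(2^d+1)\varphi(\calU)/\tau$ cuts, into subtrees with $\varphi<\tau$.
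\end{lem}

\begin{proof}
Go through the cubes $Q\in\calU$ from the smallest to the largest. Let $\calV_Q$ consist of the cubes of $\calU$ that lie in $Q$ but in no stopping cube $Q'\subsetneq Q$. This is a subtree with top $Q$. Declare $Q$ a stopping cube if $\varphi(\calV_Q)\geq\tau$. The subtrees $\calV_Q$ of the stopping cubes are disjoint, so there are at most $\varphi(\calU)/\tau$ stopping cubes.

Cut at every stopping cube other than the top of $\calU$, and at all dyadic children of stopping cubes that belong to $\calU$. Consider a resulting subtree with top $Q$. If $Q$ is a stopping cube, the subtree is $\{Q\}$. Otherwise it is contained in $\calV_Q$. In both cases $\varphi<\tau$ on it.
\end{proof}

\begin{prop}\label{prop:model}
For every integer $J\geq0$ we can write $G=X+Y$, where
$$
\Norm{X}{S^\rho}^\rho\lesssim\sum_{j=0}^J2^j\beta_{2^j}^\rho,\qquad\|Y\|\lesssim\sum_{j\geq J}\beta_{2^j}.
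$$
\end{prop}

\begin{proof}
Let $N_j(\calU)$ be the largest number of disjoint subtrees of $\calU$ with $B>\beta_{2^j}$. By (B2), $N_j$ is a control. By the definition of $\beta_{2^j}$, every partition $\calP$ satisfies
\begin{equation}\label{eq:count}
\sum_{\calU\in\calP}N_j(\calU)<2^j.
\end{equation}
Also, $N_j(\calU)<1$ implies $B(\calU)\leq\beta_{2^j}$. The function
$$
\psi=\sum_{i\geq0}4^{-i}N_{J+i}
$$
is another control. Its sum over any partition is at most $2^{J+1}$, and
\begin{equation}\label{eq:psi}
\psi(\calU)<4^{-i}\quad\Longrightarrow\quad B(\calU)\leq\beta_{2^{J+i}}.
\end{equation}

\emph{The operator $X$.} All members of $\calP_0$ have $B\leq\beta_1$. Suppose that $j<J$ and that all members of $\calP_j$ have $B\leq\beta_{2^j}$. Apply Lemma \ref{lem:stop} to each of them, with $\varphi=N_{j+1}$ and $\tau=1$. This gives a partition $\calP_{j+1}$ whose members have $B\leq\beta_{2^{j+1}}$. By \eqref{eq:count} the total number of cuts is $\lesssim2^j$. By (B1) each cut removes an operator of $S^\rho$ norm at most $\beta_{2^j}$.

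Next apply the lemma to the members of $\calP_J$, with $\varphi=\psi$ and $\tau=1$. This takes $\lesssim2^J$ cuts, each removing an operator of $S^\rho$ norm at most $\beta_{2^J}$. Call the resulting partition $\calR_0$, and put
$$
Y=G_{\calR_0},\qquad X=G-Y.
$$
Then $X$ is the sum of all the removed operators. For $\rho=1$ its bound follows from the triangle inequality. For $\rho=2$ it follows because the kernels of the removed operators live on disjoint sets.

\emph{The operator $Y$.} Suppose that $\psi<4^{-i}$ on the members of $\calR_i$, as is the case for $i=0$. Apply Lemma \ref{lem:stop} to each member, with $\varphi=\psi$ and $\tau=4^{-i-1}$, and call the result $\calR_{i+1}$. Each member is cut at most $4(2^d+1)$ times. By \eqref{eq:psi} and (B1), each cut removes an operator of norm at most $\beta_{2^{J+i}}$. The difference $G_{\calR_i}-G_{\calR_{i+1}}$ is block diagonal with respect to the disjoint sets $\calU^*$, $\calU\in\calR_i$. Its norm is the largest norm of a block, and therefore
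$$
\|G_{\calR_i}-G_{\calR_{i+1}}\|\lesssim\beta_{2^{J+i}}.
$$
For large $i$ we have $\beta_{2^{J+i}}=0$, and then $G_{\calR_i}=0$ by \eqref{eq:psi} and (B3). Summing over $i$ gives the bound for $Y$.
\end{proof}

\subsection{Conclusion of the proof}\label{sect:end}
Let $2^J\leq n<2^{J+1}$. By \eqref{eq:KyFan}, H\"older's inequality, Proposition \ref{prop:model} and Lemma \ref{lem:beta},
\begin{align*}
\frac1n\sum_{j\leq n}s_j(G)&\leq n^{-1/\rho}\Norm{X}{S^\rho}+\|Y\|\\
&\lesssim\Big(\frac1n\sum_{j\leq n}a_j^\rho\Big)^{1/\rho}+a_{\lceil n/4\rceil}+\sum_{j>n}\frac{a_j}j.
\end{align*}
Here we used that $a$ is non-increasing. For the same reason the middle term is dominated by the first. Thus every model operator satisfies \eqref{eq:upper}, uniformly in $\calH$.

For each $t$, choose finite families $\calH^t_l$ increasing to $\calD^t$ as $l\to\infty$. Let $T_l$ be the sum of the corresponding $2^d$ model operators. Then $T_l$ satisfies \eqref{eq:upper} uniformly in $l$. The case $n=1$ shows that the $T_l$ are uniformly bounded, so a subsequence converges in the weak operator topology to some $T$. By \eqref{eq:KyFan}, $T$ satisfies \eqref{eq:upper}. The right-hand side of \eqref{eq:upper} tends to zero as $n\to\infty$, so $T$ is compact.

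Finally, let $E,F$ be disjoint compact sets. By \eqref{eq:supp}, only finitely many $\theta_I$ are non-zero on $E\times F$. Hence $1_ET_l1_F$ is the integral operator with kernel $1_{E\times F}k$ for all large $l$, and $T$ has kernel $k$. This completes the proof of Theorem \ref{thm:main}. \qed

\section{Commutators, Toeplitz products and model spaces}

We now prove Theorem \ref{thm:app}. In parts (b) and (c) we identify $\C$ with $\R^2$ and use the smooth elliptic kernel $K(z,w)=1/(z-w)$.

\begin{proof}[Proof of Theorem \ref{thm:app}, part 1/3, commutators]
Expanding the product shows that $k$ has the form \eqref{eq:k} with $r=2^M$. Hence Theorem \ref{thm:main} applies.

We also check that the operator so obtained is the usual commutator, when that is defined algebraically. Let $M\geq1$, let the $b_j$ be bounded, and let $K$ be the kernel of a bounded operator. The usual commutator then has kernel $k$ and is of the form $C=[b,T']$, with $b=b_M$ and $T'$ bounded. Let $E_j$ be the dyadic conditional expectations for the measure $\sigma+\omega$. In the notation of Section \ref{sect:unique},
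$$
\Pi_jC=[b-E_jb,\Pi_jT'].
$$
This tends to zero weakly, since $E_jb\to b$ boundedly almost everywhere. If $T$ is a compact operator with kernel $k$, it follows that $C-T=\Pi_jC-\Pi_jT\to0$ weakly, so that $C=T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:app}, part 2/3, operators on $H^2$]
Let $\mathsf S$ be the shift on $H^2$. Since $\mathsf S^*e_w=\bar we_w$, the hypothesis says that
$$
X-\mathsf SX\mathsf S^*=\sum_i\langle\cdot,v_i\rangle u_i.
$$
Let $\widetilde X=XP_+$, acting on $L^2(\T)$. Since $P_+M_{\bar z}=\mathsf S^*P_+$, we have $\widetilde X-M_z\widetilde XM_{\bar z}=\sum_i\langle\cdot,v_i\rangle u_i$. Put
$$
k(z,w)=\frac{\Phi_X(z,w)}{1-z\bar w}=-w\Phi_X(z,w)K(z,w),\qquad z,w\in\T.
$$
Let $E,F\subset\T$ be disjoint and compact. The difference $Z$ between $1_E\widetilde X1_F$ and the operator with kernel $1_{E\times F}k$ satisfies $M_zZ=ZM_z$. The operators $M_z$ on $L^2(E)$ and on $L^2(F)$ have disjoint spectra. By Rosenblum's theorem \cite{Ros}, an operator that intertwines two operators with disjoint spectra is zero. Hence $\widetilde X$ has kernel $k$, and the lower bound follows.

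Conversely, let $a\in\ell^{p,q}$ and let $T$ be given by Theorem \ref{thm:main}. The operator $\widetilde X-T$ has kernel zero. It therefore commutes with all indicator functions, and is multiplication by some $h\in L^\infty(\T)$. For $j\geq1$ we have $\widetilde X\bar z^j=0$, while $T\bar z^j\to0$ by compactness. So $\Norm{h}{2}=\Norm{T\bar z^j}{2}\to0$, and $\widetilde X=T$.

It remains to check the examples. As $\mathsf S$ is invertible modulo rank one, $X-\mathsf SX\mathsf S^*$ has finite rank exactly when $\mathsf SX-X\mathsf S$ does. The operators with this property form an algebra that contains all Toeplitz operators. For the Hankel operators $H_{\bar f}=P_-M_{\bar f}$ we have
\begin{align*}
\langle H_{\bar g}e_w,H_{\bar f}e_z\rangle&=\langle f\bar ge_w,e_z\rangle-\langle P_+(\bar ge_w),P_+(\bar fe_z)\rangle\\
&=\big(P_+(f\bar g)(z)+P_-(f\bar g)(w)-f(z)\overline{g(w)}\big)e_w(z),
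\end{align*}
where functions on $\T$ are extended harmonically. Since $f\bar g\in L^2$, this has the required form with $r=3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:app}, part 3/3, model spaces]
The orthogonal projection of $L^2(\T)$ onto $H^2\ominus\theta H^2$ is given, for $z\in\D$, by
$$
P_\theta f(z)=\int_\T\frac{1-\theta(z)\overline{\theta(w)}}{1-z\bar w}f(w)\ud m_\T(w)=\int_\T k(z,w)\,w\overline{\theta(w)}f(w)\ud m_\T(w).
$$
Multiplication by $w\overline{\theta(w)}$ is unitary on $L^2(\T)$. So the embedding is bounded exactly when $Wf(z)=\int_\T k(z,w)f(w)\ud m_\T(w)$ defines a bounded operator $L^2(\T)\to L^2(\mu)$, and the two have the same singular values. If $W$ is bounded, it has kernel $k$. Conversely, any bounded $T$ with kernel $k$ satisfies $1_ET=1_EW$ for all compact $E\subset\D$, so that $T=W$. The claim follows from Theorem \ref{thm:main}.
\end{proof}

\end{document}
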